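# Short branching proofs force flatness: lower bounds for branch-and-cut on random integer programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a geometric method for proving size lower bounds for branch-and-bound with arbitrary split disjunctions and split cuts. It shows that a convex set refuted by a tree of size $S$ contains no ellipsoid of lattice width above $(\log S)^{5/2+o(1)}$, in any dimension. For Gaussian programs with $n$ general integer variables and $\Theta(n)$ constraints, it gives the lower bound $2^{n^{1/4-o(1)}}$. For random knapsacks with variables in $\{0,\dots,U\}$, $U\le n^{1/10}$, it gives $2^{\Omega(U/\log^3U)}$. The bounds are unconditional and allow coefficients of any size.

## 1. Introduction

Borst, Dadush, Huiberts and Tiwari [1], building on Dey, Dubey and Molinaro [2], showed that branch-and-bound solves Gaussian binary programs with $m$ constraints using $n^{\mathrm{poly}(m)}$ nodes. Borst, Dadush and Mikulincer [3] extended this to other distributions. These bounds are polynomial only for fixed $m$.

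Can cutting planes and branching on well-chosen lattice directions make random integer programs easy in general? For general integer variables, we prove that they cannot.

### The model

A *branching tree* is a finite binary tree. The two edges leaving each internal node are labelled by one of the following:

- a *split*: $a\cdot x\le\beta$ or $a\cdot x\ge\beta+1$, with $a\in\mathbb Z^n$ and $\beta\in\mathbb Z$;
- a *free branching*: $a\cdot x\le\beta$ or $a\cdot x>\beta$, with $a,\beta$ real.

The tree *refutes* a set $P$ if no point of $P$ satisfies all labels on any root-to-leaf path. Let $\mathrm{BB}(P)$ be the least number of leaves of such a tree, or $\infty$ if there is none. It is monotone in $P$.

This model contains Stabbing Planes [4] and branch-and-cut with split cuts, including Chvátal–Gomory and Gomory mixed-integer cuts. To add a cut, branch freely on it and close the violating side with the split that justifies it. This costs two leaves. So a branch-and-cut run that solves $\max\{c\cdot x:x\in P\cap\mathbb Z^n\}$ with $s$ nodes and cuts gives a tree with $O(s)$ leaves refuting $P\cap\{c\cdot x>\mathrm{OPT}\}$. We call $s$ the *size* of the run.

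### Previous lower bounds

Chvátal [5] proved that random knapsacks are hard for branching on single variables. General disjunctions are much stronger: Pataki, Tural and Wong [6] showed that they solve random programs with sufficiently large coefficients in linear size.

For general disjunctions, Dadush and Tiwari [7] and Dey, Dubey and Molinaro [8] proved exponential lower bounds. Their instances have exponentially many constraints or use continuous variables.

For pure integer programs of polynomial size, Gläser and Pfetsch [9] proved the bound $2^{\Omega(n^{1/6-\epsilon})}$ for clique-colouring programs and $2^{n^{\Omega(1)}}$ for random $\Theta(\log n)$-CNFs with superlinearly many clauses. Like the earlier bounds for cutting planes [10–13], theirs reduce to monotone circuit lower bounds by interpolation.

To my knowledge, no superpolynomial lower bound was known in this model for Gaussian programs, for random knapsacks, or for any natural distribution with $O(n)$ constraints.

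### Results

Logarithms are to base 2, and $|\cdot|$ is the Euclidean norm. A *rational flat* $G$ is an affine subspace whose direction space is spanned by integer vectors. It is a *lattice flat* if it also contains an integer point. Put
$$v(K\cap G)=\frac{\mathrm{vol}_{\dim G}(K\cap G)}{\det(\mathbb Z^n\cap(G-G))},\qquad v(K)=\mathrm{vol}_n(K).$$

**Definition.** Let $1\le J<n$ be an integer. A convex body $K\subset\mathbb R^n$ is *$(\tau,J)$-spread* if $v(K\cap G)\le\tau^{-j}v(K)$ for every rational flat $G$ of codimension $j\le J$.

Equivalently, if $X$ is uniform in $K$ and $M:\mathbb Z^n\to\mathbb Z^j$ is a surjective linear map with $j\le J$, then $MX$ has density at most $\tau^{-j}$.

**Theorem 1 (main theorem).** There is an absolute constant $C$ such that, if $K$ is $(\tau,J)$-spread and $k=\log\mathrm{BB}(K)$, then
$$J\le 3k^2\qquad\text{or}\qquad \tau\le Ck\log^3(2J).$$

The first consequence is a flatness theorem in which the logarithm of the proof size replaces the dimension. The *lattice width* of $E$ is $\min_{a\in\mathbb Z^n\setminus 0}\max_{x,y\in E}a\cdot(x-y)$.

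**Theorem 2 (size versus width).** If $P$ contains an ellipsoid of lattice width $w$ and $k=\log\mathrm{BB}(P)$, then $w=O(k^{5/2}\log^3(2k))$.

**Theorem 3 (Gaussian programs).** Fix $\alpha\ge10^4$. Let $10^4m\le n\le\alpha m$, and let $U\ge n^8$ be an integer. Let $A\in\mathbb R^{m\times n}$, $b$ and $c$ have independent $N(0,1)$ entries. With probability $1-O(1/n)$, every branch-and-cut run that solves
$$\max\{c\cdot x:\ Ax\le Ub,\ 0\le x\le U,\ x\in\mathbb Z^n\}$$
has size $2^{\Omega(n^{1/4}/\log^{7/4}n)}$. The constants depend only on $\alpha$.

**Theorem 4 (random knapsacks).** Let $U$ be odd with $3\le U\le n^{1/10}$. Let $a_1,\dots,a_n$ be independent and uniform in $\{1,\dots,(2U)^n\}$, and let $b=\lfloor \frac U2\sum_i a_i\rfloor$. With probability $1-e^{-\Omega(n)}$, every branch-and-cut run that solves
$$\max\{a\cdot x:\ a\cdot x\le b,\ 0\le x\le U,\ x\in\mathbb Z^n\}$$
has size $2^{\Omega(U/\log^3U)}$.

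This is superpolynomial already for $U\approx\log^2n$. In contrast, the equation $a\cdot x=b$ is easy for general disjunctions once the coefficient range exceeds $(12Un^{3/2})^n$ [6].

**Theorem 5 (almost every lattice).** Let $K\subset\mathbb R^n$ be any convex body of volume $2^{-n}$, for example a simplex. Let $L$ be a Haar-random lattice of determinant 1. With probability $1-O(2^{-n})$, a uniformly random translate of $K$ modulo $L$ contains no point of $L$, and every tree refuting it has $2^{\Omega(\sqrt n/\log^3n)}$ leaves.

**Scope.** The method needs variables of more than logarithmic range to give superpolynomial bounds. It gives nothing for binary programs, because a body in $[0,1]^n$ has $\tau\le1$. Theorem 3 uses the linear program of [1], scaled by $U$, with $n=\Theta(m)$. The setting of [1] is $U=1$ and $n=\Omega(m^{4.5})$.

## 2. Tools

All definitions make sense for an arbitrary lattice, by a linear change of variables, and for bodies inside a rational flat. A branching tree restricts to a branching tree on any lattice flat.

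Spreadness is invariant under translation. If $K$ is $(\tau,J)$-spread, then $\lambda K$ is $(\lambda\tau,J)$-spread.

For a lattice $L$ with dual $L^*$, let $\Lambda_G$ be the sublattice of $L^*$ orthogonal to $G-G$. The standard identity $\det(L\cap(G-G))=\det L\cdot\det\Lambda_G$ gives
$$\frac{v(K\cap G)}{v(K)}=\frac{\mathrm{vol}(K\cap G)}{\mathrm{vol}(K)\,\det\Lambda_G}.\tag{1}$$

We use the following published facts.

- **Grünbaum [14].** A halfspace containing the centroid of a convex body contains at least a $1/e$ fraction of its volume.
- **Reis–Rothvoss [15].** There is $C_0\ge1$ with the following property. Suppose a convex body $Q\subset\mathbb R^j$ satisfies $\mathrm{vol}_i(MQ)\ge(C_0\log^3(2j))^i$ for all $i\ge1$ and all surjective linear $M:\mathbb Z^j\to\mathbb Z^i$. Then every translate of $Q$ contains an integer point.
- **Minkowski.** A lattice $\Lambda$ of rank $j$ has a nonzero vector of length at most $\sqrt j\,(\det\Lambda)^{1/j}$.
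- **Ball [16] and Vaaler [17].** Sections of a unit cube of codimension $j$ have volume at most $2^{j/2}$. Central sections have volume at least 1.

Two more facts are used only for Theorem 5.

- **Siegel–Rogers [18].** Let $j<n$ and let $\Omega\subset(\mathbb R^n)^j$ be a Borel set. The expected number of linearly independent $j$-tuples in $\Omega$ from a Haar-random lattice of determinant 1 is $\mathrm{vol}(\Omega)$.
- **Klartag–Lehec [19].** A logconcave density on $\mathbb R^j$ with identity covariance is at most $e^{O(j)}$.

**Lemma 6.** Suppose $\Lambda$ has rank $j$ and determinant less than $\eta^j$, while each sublattice of rank $i<j$ has determinant at least $\eta^i$. Then $\Lambda$ has a basis of vectors of length at most $j\eta$.

*Proof.* Take a Korkine–Zolotarev basis. The projection of $\Lambda$ orthogonally to the first $i<j$ basis vectors has determinant less than $\eta^{j-i}$. By Minkowski's theorem, every Gram–Schmidt vector therefore has length at most $\sqrt j\,\eta$. The basis is size-reduced, so its squared lengths are at most $j\eta^2(1+\frac{j-1}4)\le j^2\eta^2$. ∎

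## 3. Proof of Theorem 1

A tree with $S$ leaves can have depth $S-1$, and every split on a path can remove part of the body. We avoid following paths by shrinking the tree in $O(\log S)$ rounds. In each round we write the current body as $C=(1-\varepsilon)C+\varepsilon C$. The large summand retains volume. The small summand lets us cross the gap of a split, and then lets us move any directions that have become thin to integer values.

The first lemma is the usual separator argument for trees.

**Lemma 7.** Suppose a tree with $S\ge2$ leaves refutes $C$. Then there are branchings $(H_i,H_i')$, $1\le i\le s<S$, with the following property. If $Q_0=\bigcap_iH_i$ and $Q_i=H_i'$, then $\mathrm{BB}(C\cap Q_i)\le 2S/3$ for all $0\le i\le s$.

*Proof.* Descend through heavier children to the first node $z$ with at most $2S/3$ leaves below it. It has more than $S/3$ leaves below it. Let $H_1,\dots,H_s$ be the labels on the path to $z$, and let $H_i'$ be the opposite labels. The subtree at $z$ refutes $C\cap Q_0$.

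For $i\ge1$, delete that subtree and replace the parent of $z$ by the sibling of $z$. Only the leaves below the sibling change, by losing the label $H_s'$. If $i=s$, then $Q_i$ supplies that label. If $i<s$, these leaves still carry $H_i$, which is disjoint from $Q_i$. ∎

**Lemma 8.** Let $C\subset\mathbb R^d$ be $(\sigma,r)$-spread. Let $0<\varepsilon<1$ satisfy $\varepsilon\sigma\ge11$. Let $Q_0,\dots,Q_s$ arise from $s$ branchings as in Lemma 7. Then for some $i$ there are convex bodies $A\subseteq C$ and $E$ such that
$$(1-\varepsilon)A+E\subseteq C\cap Q_i,\qquad \mathrm{vol}(A)\ge\frac{\mathrm{vol}(C)}{s+1},$$
and $E$ is $(\varepsilon\sigma/11,r)$-spread.

*Proof.* If a branching has normal vector zero, one of its sides is all of $\mathbb R^d$. If that side is $H_i'$, take $A=C$ and $E=\varepsilon C$. Otherwise discard the branching.

Move the origin to the centroid of $C$. This translation can be absorbed into $E$. There are $a_i\ne0$ and real $\beta_i$ with
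$$H_i\supseteq\{a_i\cdot x<\beta_i\},\qquad H_i'\supseteq\{a_i\cdot x\ge\beta_i+1\}.$$

Let $h_i=\max_{x\in C}a_i\cdot x$. For a split, $a_i$ is integral, so $a_i\cdot X$ has density at most $1/\sigma$ when $X$ is uniform in $C$. Grünbaum's theorem then gives $h_i\ge\sigma/e$. For a free branching we may rescale $(a_i,\beta_i)$ so that the same bound holds. In both cases $\varepsilon h_i\ge4$.

Define
$$A_0=\{x\in C:(1-\varepsilon)a_i\cdot x\le\beta_i-\varepsilon h_i/2\text{ for all }i\},$$
$$A_i=\{x\in C:(1-\varepsilon)a_i\cdot x\ge\beta_i-\varepsilon h_i/2\}\qquad(i\ge1).$$
These convex sets cover $C$. Let $A$ be one of largest volume.

If $A=A_0$, take $E=\frac\varepsilon4C$. The set $(1-\varepsilon)A+E$ lies in $C$, and on it $a_i\cdot x\le\beta_i-\varepsilon h_i/4<\beta_i$ for every $i$.

If $A=A_i$ with $i\ge1$, choose $p\in C$ with $a_i\cdot p=h_i$. Put
$$C^+=\{x\in C:a_i\cdot x\ge0\},\qquad E=\tfrac{3\varepsilon}4p+\tfrac\varepsilon4C^+.$$
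The set $(1-\varepsilon)A+E$ lies in $C$, and on it $a_i\cdot x\ge\beta_i+\varepsilon h_i/4\ge\beta_i+1$. Since $\mathrm{vol}(C^+)\ge\mathrm{vol}(C)/e$, the body $C^+$ is $(\sigma/e,r)$-spread.

In both cases $E$ is spread as claimed, because $4e<11$. ∎

**Lemma 9.** Let $\theta=C_0\log^3(2J)$ and $1\le j\le r\le J$. If $E\subset\mathbb R^d$ is $(\theta,r)$-spread and $M:\mathbb Z^d\to\mathbb Z^j$ is surjective, then every translate of $ME$ contains an integer point.

*Proof.* Let $M':\mathbb Z^j\to\mathbb Z^i$ be surjective. The set $M'ME$ supports a probability density bounded by $\theta^{-i}$, so its volume is at least $\theta^i$. Apply the Reis–Rothvoss theorem. ∎

**Proof of Theorem 1.** Assume $S=\mathrm{BB}(K)$ is finite. Since $K$ is nonempty, $S\ge2$ and $k\ge1$. Suppose, for a contradiction, that $J>3k^2$ and $\tau\ge264k\theta$. Set
$$R=\lceil\log_{3/2}S\rceil\le3k,\qquad \varepsilon=\frac1{2R},\qquad T=\frac\tau2.$$

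For $t=0,\dots,R$ we construct a rational flat $G_t$ of codimension $j_t<J$ and a convex body $B_t$ in $G_t$, with $B_t\subseteq K$, such that:

1. $T^{j_t}v(B_t)\ge S^{-t}v(K)$.
2. $B_t$ is $(T,J-j_t)$-spread in $G_t$.
3. Some translate $C_t$ of $(1-\varepsilon)^tB_t$ lies in a lattice flat parallel to $G_t$ and has $\mathrm{BB}(C_t)\le(2/3)^tS$.

At $t=R$, a tree with one leaf would refute the nonempty set $C_R$, which is impossible.

Start with $B_0=C_0=K$. Suppose stage $t<R$ has been constructed.

*Shrinking the tree.* Work in lattice coordinates on the flat of $C_t$. Since $(1-\varepsilon)^t\ge1/2$, the body $C_t$ is $(\tau/4,J-j_t)$-spread. Also $\varepsilon\tau/4\ge11\theta$. Lemmas 7 and 8 give a body $A\subseteq C_t$ of relative volume at least $1/S$ and a $(\theta,J-j_t)$-spread body $E$ with
$$\mathrm{BB}\big((1-\varepsilon)A+E\big)\le(2/3)^{t+1}S.\tag{2}$$
Let $A'\subseteq B_t$ correspond to $A$ under the homothety from $B_t$ to $C_t$.

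*Restoring spreadness.* Among the rational flats $G\subseteq G_t$ of codimension at most $J$ in $\mathbb R^n$, choose $G_{t+1}$ to maximize
$$T^{\operatorname{codim}G}\,v(A'\cap G).$$
This is a lattice analogue of density restoration in communication complexity [20].

The maximum is attained. Sections of $A'$ have bounded Euclidean volume, and only finitely many sublattices have determinant below a given bound. So only finitely many directions can compete with $G=G_t$. For a fixed direction, section volume is upper semicontinuous and compactly supported.

Put $B_{t+1}=A'\cap G_{t+1}$. Comparing with $G=G_t$ gives property 1. Since $K$ is $(\tau,J)$-spread,
$$S^{-(t+1)}v(K)\le T^{j_{t+1}}v(K\cap G_{t+1})\le2^{-j_{t+1}}v(K).$$
Hence $j_{t+1}\le Rk\le3k^2<J$. Comparing with the flats inside $G_{t+1}$ gives property 2.

*Moving to a lattice flat.* Let $A''\subseteq A$ correspond to $B_{t+1}$, and let $j=j_{t+1}-j_t$. In lattice coordinates, $(1-\varepsilon)A''$ spans a flat $\{Mx=u\}$, where $M$ maps onto $\mathbb Z^j$ and $u$ is real. By Lemma 9, some $z\in E$ satisfies $u+Mz\in\mathbb Z^j$. If $j=0$, take any $z\in E$.

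By (2), the body $C_{t+1}=(1-\varepsilon)A''+z$ satisfies property 3. ∎

## 4. Ellipsoids and random lattices

**Proof of Theorem 2.** Let $S=2^k$ be finite, and let $J=\lfloor3k^2\rfloor+1\le4k^2$. We may assume $n>J$: add unused variables and give the ellipsoid semi-axes $w/2$ in the new coordinates.

Choose coordinates in which the ellipsoid is the unit ball. Nonzero dual lattice vectors then have length at least $w/2$.

Each leaf region is convex and misses the ball, so it lies in a halfspace $\{\xi_\ell\cdot x\ge1\}$ with $|\xi_\ell|=1$. The same tree therefore refutes
$$K=\{x:|x|\le r,\ \xi_\ell\cdot x\le\tfrac12\text{ for all }\ell\},\qquad r=\sqrt{n/(8\ln 2S)}.$$
Each of the $S$ inequalities removes at most a fraction $e^{-n/(8r^2)}=1/(2S)$ of the ball of radius $r$. So $K$ has at least half the volume of that ball.

The volumes $\omega_i$ of unit balls satisfy $\omega_{i-1}/\omega_i\le\sqrt i$. By (1) and Minkowski's theorem, a rational flat of codimension $1\le j\le J$ satisfies
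$$\frac{v(K\cap G)}{v(K)}\le2\Big(\frac{\sqrt n}r\Big)^j\Big(\frac{2\sqrt j}w\Big)^j\le\Big(\frac{32k^{3/2}}w\Big)^j.$$
Since $J>3k^2$, Theorem 1 gives $w/(32k^{3/2})\le Ck\log^3(2J)$. ∎

**Proof of Theorem 5.** A random translate of $K$ contains $2^{-n}$ lattice points in expectation, which proves the first claim.

By invariance of Haar measure, assume the uniform distribution on $K$ has covariance $\gamma^2I$. A ball minimizes the second moment at a given volume, so $\gamma=\Omega(1)$. Marginals of $K$ are logconcave, so the Klartag–Lehec theorem gives $\mathrm{vol}(K\cap G)/\mathrm{vol}(K)\le e^{O(j)}$ in codimension $j$.

Let $J=\lfloor n/\log n\rfloor$. Suppose $L^*$ has a sublattice of rank $j\le J$ and determinant below $\eta^j$. Take $j$ minimal. By Lemma 6, $L^*$ contains an independent tuple in
$$\Omega_j=\{(v_1,\dots,v_j):|v_i|\le j\eta,\ \mathrm{vol}_j(v_1,\dots,v_j)<\eta^j\}.$$

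To bound $\mathrm{vol}(\Omega_j)$, first take $\eta=1$ and integrate over the $v_i$ in order. The component of $v_i$ in the span of its predecessors ranges over a set of volume at most $(2j)^{i-1}$. Its orthogonal component has length $\rho_i\le j$ and contributes
$$(n-i+1)\,\omega_{n-i+1}\,\rho_i^{n-i}\,d\rho_i.$$
Since $\prod\rho_i<1$, we have $\prod\rho_i^{n-i}\le\prod\rho_i^{j-i}\le j^{j^2}$. Rescaling and using $n^j\le2^n$,
$$\mathrm{vol}(\Omega_j)\le\eta^{nj}(2j)^{3j^2}\,O(n^{-1/2})^{(n-j)j}\le(C_1\eta/\sqrt n)^{nj}$$
for an absolute constant $C_1$.

Take $\eta=\sqrt n/(2C_1)$. The dual lattice is also Haar-random, so by the Siegel–Rogers formula such a sublattice exists with probability at most $\sum_{j\ge1}2^{-nj}$. Otherwise, by (1), every translate of $K$ is $(\Omega(\sqrt n),J)$-spread. Apply Theorem 1. ∎

## 5. Gaussian programs: proof of Theorem 3

We find a spread parallelepiped at the optimal LP vertex, all of whose points are better than the integer optimum. Assume $n$ is large, and consider the unscaled LP
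$$\max\{c\cdot y:Ay\le b,\ y\in[0,1]^n\}.$$

### Step 1: the optimal basis

Write $A_l$ for column $l$ of $A$. With probability $1-e^{-\Omega(n)}$,
$$\|A\|\le3\sqrt n,\quad |b|,|c|\le2\sqrt n,\quad\|c\|_1\le n,\quad \sum_l(-u\cdot A_l)^+\ge\frac{n|u|}4\ \text{ for all }u.\tag{3}$$
The last bound is the Gaussian embedding lemma of [1, Section 3] with $\epsilon=1/9$. Its failure probability is at most $2\cdot19^me^{-n/(648\pi)}$. The other bounds are standard.

Under (3), the dual objective $b\cdot u+\sum_l(c_l-u\cdot A_l)^+$ is at least $n|u|/8-n$, and at $u=0$ it is at most $n$. So the LP is feasible, and its optimal dual solution has $|u|\le16$.

For sets $I$ of rows and $F$ of columns with $|I|=|F|=d$, let $D=A_{I,F}$. Define:

- $u_I=D^{-\mathsf T}c_F$, with $u=0$ outside $I$, and $r=c-A^{\mathsf T}u$;
- $y_l=\mathbf 1[r_l>0]$ for $l\notin F$, with $y_F$ determined by $(Ay)_I=b_I$;
- $s=b-Ay$.

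Call $(I,F)$ *optimal* if $u_I>0$, $y_F\in(0,1)^d$ and $s_{I^c}>0$. Almost surely, a feasible LP has exactly one optimal pair, and its $y$ is the optimal solution.

For a fixed pair, $y$ is independent of the rows of $(A,b)$ outside $I$. Hence $s_{I^c}>0$ has probability $2^{-(m-d)}$. For a small constant $\delta=\delta(\alpha)>0$,
$$\sum_{d<\delta n}\binom md\binom nd2^{-(m-d)}=e^{-\Omega(n)}.$$
So, except with this probability, the optimal pair has $d\ge\delta n$.

### Step 2: the integrality gap

We show that for some constant $\kappa\in(0,1)$, with probability $1-e^{-\Omega(n)}$,
$$\mathrm{OPT}<U\,c\cdot y-\kappa n|u|.\tag{4}$$

Fix any pair with $d\ge\delta n$, without conditioning on optimality. Put
$$X_1=\prod_{l\notin F}\Big(1+\frac{|u|}{|r_l|}\Big),\qquad X_2=\prod_{i\in I}\frac{|u|}{\sqrt d\,|u_i|},\qquad X_3=\frac{\sqrt{d!}}{|\det D|}.$$
Each satisfies $\mathbb E X_i^{1/2}\le e^{O(n)}$:

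- Given $(D,c_F)$, the $r_l$ with $l\notin F$ are independent $N(0,1+|u|^2)$ variables. This handles $X_1$.
- The direction of $u_I$ is uniform. For a standard Gaussian $g\in\mathbb R^d$, independence of length and direction gives $\mathbb E X_2^{1/2}=(\mathbb E|g_1|^{-1/2})^d/(d^{d/4}\,\mathbb E|g|^{-d/2})$. The denominator is at least 1 by Jensen's inequality.
- $|\det D|$ is a product of independent $\chi_1,\dots,\chi_d$ variables, and $\mathbb E(\sqrt i/\chi_i)^{1/2}=O(1)$.

There are at most $4^n$ pairs. By Markov's inequality, with probability $1-e^{-\Omega(n)}$ they all satisfy $X_1X_2X_3\le e^{O(n)}$. Fix $(A,c)$ with this property and with $\|A\|\le3\sqrt n$.

If the pair is optimal and $x$ is feasible for the integer program, then
$$U c\cdot y-c\cdot x=\sum_{i\in I}|u_i|\sigma_i+\sum_{l\notin F}|r_l|z_l,\tag{5}$$
where $\sigma=(Ub-Ax)_I\ge0$ and $z_l=|x_l-Uy_l|\in\mathbb Z_{\ge0}$. The vector $z$ determines $x_{F^c}$. Thus a failure of (4) yields an integer point with
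$$\sum_l|r_l|z_l\le\kappa n|u|,\qquad \sigma\in\Delta:=\Big\{\sigma\ge0:\sum_i|u_i|\sigma_i\le\kappa n|u|\Big\}.$$

The number of possible $z$ is at most
$$e^{\kappa n}\prod_{l\notin F}(1-e^{-|r_l|/|u|})^{-1}\le e^nX_1,$$
and $\mathrm{vol}(\Delta)=(\kappa n)^dd^{d/2}X_2/d!$.

Let $f$ be the density of $Ub_I$. Since $\|D\|\le U$, for $q\in[0,1]^d$ we have
$$f(w)\le e^{d/2}(2\pi U^2)^{-d/2}\exp\big(-|w+Dq|^2/(4U^2)\big).$$
Integrating over $q$ and summing over integer translates gives
$$\sum_{x_F\in\mathbb Z^d}f(w+Dx_F)\le\frac{(2e)^{d/2}}{|\det D|}\qquad\text{for every }w.$$

So the expected number, over $b$, of integer points as above is at most
$$e^n(2e)^{d/2}X_1X_2X_3\,\kappa^d\,\frac{n^d}{d!}\Big(\frac{d^d}{d!}\Big)^{1/2}\le e^{O(n)}\kappa^{\delta n}.$$
Choose $\kappa$ so that this is at most $8^{-n}$. A union bound over the pairs proves (4).

### Step 3: the shape of the optimal corner

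We show that, with probability $1-O(1/n)$, the optimal pair satisfies:

- **(a)** $y_l,\,1-y_l\ge n^{-4}$ for $l\in F$, and $s_i\ge n^{-4}$ for $i\notin I$;
- **(b)** $\|D^{-1}\|\le5n^2$;
- **(c)** $|D^{-\mathsf T}a|\ge\lambda$ for all nonzero $a\in\mathbb Z^F$, where $\lambda=\Omega(1/\sqrt{\log n})$.

Fix $I$, $F$ and the pattern $y_{F^c}$. Given $A$, the map
$$(y_F,s_{I^c},u_I,r_{F^c})\mapsto(b,c)=(Ay+s,\ A^{\mathsf T}u+r)$$
is affine with Jacobian $(\det D)^2$. Conditional on this pair and pattern being optimal, the joint density of $A$ and the new variables is therefore proportional to
$$(\det D)^2\exp\Big(-\tfrac12\big(\|A\|_{\mathrm{HS}}^2+|Ay+s|^2+|A^{\mathsf T}u+r|^2\big)\Big).\tag{6}$$
Its domain is given by $y_F\in(0,1)^d$ and sign conditions on $s,u,r$. It places no condition on $A$.

*Proof of (a).* When $\|A\|\le3\sqrt n$ and $|b|\le2\sqrt n$, moving one coordinate of $y_F$ or $s_{I^c}$ by at most $n^{-2}$ changes (6) by a factor of at most 2. The set where that coordinate is within $n^{-4}$ of a given endpoint has $n^2$ disjoint translates of this kind inside the domain. So this set, intersected with the two norm bounds, has probability at most $2n^{-2}$. Sum over the $O(n)$ endpoints.

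*A distance estimate.* Condition further on $y,s,u,r$, on the rows of $A$ outside $I$, and on $A^{\mathsf T}u$. This fixes $c$.

Let $Q$ be a $(d-1)\times d$ matrix whose rows form an orthonormal basis of $u_I^\perp$. Let $W=c_F^\perp\subset\mathbb R^F$, and let $\Gamma$ be the restriction of $QD$ to $W$. Since $D^{\mathsf T}u_I=c_F$,
$$|\det D|=\frac{|c_F|}{|u|}\,|\det\Gamma|,\qquad |Dv|=|\Gamma v|\quad(v\in W).$$

Without the determinant factor in (6), the rows of $QA_{I,[n]}$ would be independent $N(0,(\mathrm{Id}+yy^{\mathsf T})^{-1})$ vectors. Here we use $s_I=0$. So the law of $\Gamma$ is obtained by taking independent, identically distributed, centred Gaussian rows and reweighting by $(\det\Gamma)^2$. The row covariance lies between $\mathrm{Id}/(n+1)$ and $\mathrm{Id}$.

For a unit vector $\xi\in W$, put
$$t(\xi)=\min\{|Dv|:v\in W,\ \xi\cdot v=1\}.$$
This is the distance from $\Gamma\xi$ to the hyperplane $\Gamma(W\cap\xi^\perp)$. Condition on the restriction of $\Gamma$ to $W\cap\xi^\perp$. Before reweighting, $\Gamma\xi$ is a point of that hyperplane plus $N(0,\gamma^2\mathrm{Id})$ noise, with $\frac1{n+1}\le\gamma^2\le1$. The weight is proportional to $t(\xi)^2$. Hence $t(\xi)$ has the law of $\gamma\chi_3$, and
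$$\mathbb E\,t(\xi)^{-2}\le n+1,\qquad \Pr[t(\xi)\ge z]\le3e^{-z^2/4}.\tag{7}$$

*The vector $c_F$.* With probability $1-e^{-\Omega(n)}$, at most $\delta n/4$ coordinates of $c$ have absolute value below $\delta/8$. Then $c_F$ has norm $\Omega(\sqrt n)$ even after any $\delta n/2$ coordinates are deleted. Together with $|c|\le2\sqrt n$, this gives a constant $\eta>0$ such that
$$|P_Wa|\ge\eta|a|\quad\text{whenever }|\mathrm{supp}\,a|\le\delta n/2.\tag{8}$$
Here $P_W$ is the orthogonal projection onto $W$.

*Proof of (b).* For an orthonormal basis $(\xi_i)$ of $W$, we have $\|\Gamma^{-1}\|_{\mathrm{HS}}^2=\sum_it(\xi_i)^{-2}$. By (7) and Markov's inequality, $\|\Gamma^{-1}\|\le n^{3/2}$ with probability at least $1-1/n$.

Write any $v\in\mathbb R^F$ as $v_W+\zeta c_F/|c_F|$ with $v_W\in W$. Then $|\zeta|\,|c_F|=|u_I\cdot Dv|\le16|Dv|$, so $|\zeta|\le|Dv|$. Consequently
$$|v_W|\le n^{3/2}\big(|Dv|+3\sqrt n\,|\zeta|\big)\le4n^2|Dv|,$$
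which proves (b).

*Proof of (c).* Take $\lambda=\eta/\sqrt{8\ln n}$. If $|a|^2>\delta n/2$, then $|D^{-\mathsf T}a|\ge|a|/\|D\|\ge\lambda$.

Otherwise (8) applies. With $\xi=P_Wa/|P_Wa|$, the minimizer $v$ in the definition of $t(\xi)$ gives
$$|D^{-\mathsf T}a|\ge\frac{a\cdot v}{|Dv|}\ge\frac{\eta|a|}{t(\xi)}.$$
By (7), this is below $\lambda$ with probability at most $3n^{-2|a|^2}$. The sum over all nonzero integer $a$ is at most $3((1+3n^{-2})^n-1)=O(1/n)$.

### Step 4: the hard body

Let $\rho=\kappa\sqrt n$, and define
$$K=\{x:\ x_{F^c}=Uy_{F^c},\ \ x_F=Uy_F-D^{-1}\sigma,\ \ \sigma\in[0,\rho]^d\}.$$
This is a body in a lattice flat of dimension $d$.

On $K$, the rows in $I$ have slack $\sigma\ge0$. By (b), $|x-Uy|\le5n^3$ and $|A(x-Uy)|\le15n^{7/2}$. Both are less than $Un^{-4}$, so (a) shows that all other constraints hold on $K$.

By (5), the objective loss on $K$ is at most $\rho\sqrt d\,|u|\le\kappa n|u|$. So (4) gives $c\cdot x>\mathrm{OPT}$ throughout $K$. Every run that solves the program must therefore refute $K$.

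In the coordinates $\sigma/\rho$, the body $K$ is a unit cube. By (c), nonzero dual lattice vectors have length at least $\ell=\rho\lambda=\Theta(\sqrt{n/\log n})$. Formula (1), with the bounds of Ball and Minkowski, shows that $K$ is $(\ell/\sqrt{2J},J)$-spread for every $J<d$.

Take $J=\lfloor\ell/\log^3n\rfloor$. Theorem 1 gives
$$\log\mathrm{BB}(K)=\Omega\Big(\sqrt{\ell/\log^3n}\Big)=\Omega\big(n^{1/4}/\log^{7/4}n\big).\qquad∎$$

## 6. Random knapsacks: proof of Theorem 4

Put $N=(2U)^n$ and $J=U^2$, and assume $n$ is large.

**The equation $a\cdot x=b$ has no solution in the box.** An integer solution would satisfy $\sum_ia_i(2x_i-U)\in\{0,-1\}$. Each coefficient $2x_i-U$ is odd and hence nonzero, so this has probability at most $2/N$ for a fixed $x$. The union bound is $2(U+1)^n/N\le2(2/3)^n$. So we may assume $\mathrm{OPT}<b$.

With probability $1-e^{-\Omega(n)}$, at least $n/8$ of the $a_i$ lie in $[N/4,N/2]$. In that case $|a|\ge N\sqrt n/12$.

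**Claim.** With probability $1-e^{-\Omega(n)}$, we have $\mathrm{dist}(\lambda a,\mathbb Z^n)>J$ for all $\lambda\in[1/N,1/2]$.

*Proof.* Since $|a|\le N\sqrt n$, it suffices to prove distance greater than $2J$ for the multiples of $1/(2Nn)$ in this interval. There are at most $Nn$ of them.

Fix one such $\lambda$ and put $\epsilon=3J/\sqrt n$. By Dirichlet's theorem, $|\lambda-p/q|\le1/(qN)$ for some coprime $p,q$ with $1\le q\le N$. Write $\|\cdot\|_{\mathbb T}$ for the distance to $\mathbb Z$.

*Case $q\ge1/\epsilon$.* If $\|\lambda a_i\|_{\mathbb T}\le\epsilon$, then $\|pa_i/q\|_{\mathbb T}\le\epsilon+1/q$. This allows at most $2\epsilon q+3\le5\epsilon q$ residues of $a_i$ modulo $q$, so it has probability at most $10\epsilon$.

Distance at most $2J$ would force this event for at least $n/2$ indices. Over all such $\lambda$, the total probability is at most
$$Nn\,2^n(10\epsilon)^{n/2}=n\big(480U^4/\sqrt n\big)^{n/2}=e^{-\Omega(n)}.$$

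*Case $q<1/\epsilon$.* Only $n^{O(1)}$ grid points are of this kind. Summing a geometric series gives $|\mathbb E\cos(2\pi\lambda a_i)|\le1/(2N\lambda)\le1/2$. By Hoeffding's inequality, except with probability $e^{-n/32}$,
$$\frac n4\le\sum_i\big(1-\cos(2\pi\lambda a_i)\big)\le2\pi^2\,\mathrm{dist}(\lambda a,\mathbb Z^n)^2.$$
So the distance exceeds $2J$. ∎

The claim implies $\gcd(a)=1$, since otherwise $\lambda=1/\gcd(a)$ violates it. Thus $\{a\cdot x=b\}$ is a lattice flat. Its dual lattice is $\Lambda=\pi(\mathbb Z^n)$, where $\pi$ now denotes orthogonal projection onto $a^\perp$.

**Short vectors of $\Lambda$ have short integer lifts.** Let $z-\lambda a\in\Lambda$ have length at most $J$, with $z\in\mathbb Z^n$. Subtracting an integer multiple of $a$ from $z$, we may assume $|\lambda|\le1/2$. By the claim, $|\lambda|<1/N$.

The coordinates with $a_i\in[N/4,N/2]$ then give $J\ge\frac{|\lambda|N}4\sqrt{n/8}$. Hence $|\lambda a|\le12J$ and $|z|\le13J$.

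**Every sublattice of $\Lambda$ of rank $j\le J$ has determinant at least $2^{-j}$.** Otherwise, take a counterexample of least rank $j$. By Lemma 6, it has a basis $\pi(z_1),\dots,\pi(z_j)$ with $z_i\in\mathbb Z^n$ and $|z_i|\le13J$.

The $z_i$ are supported on a common set $Z$ of at most $169J^3=o(n)$ coordinates. They are independent integer vectors, so they span a parallelepiped of volume at least 1. Projection by $\pi$ multiplies that volume by at least
$$\sqrt{1-|a_Z|^2/|a|^2}\ge\sqrt{1-144|Z|/n}\ge\tfrac12.$$
This contradicts the choice of the sublattice.

**The hard body.** The hyperplane $a\cdot x=b$ contains a point $x_0$ within distance $1/2$ of the centre of $[0,U]^n$. So
$$K=x_0+\big([-U/4,U/4]^n\cap a^\perp\big)$$
is feasible for the LP relaxation, and $a\cdot x=b>\mathrm{OPT}$ on it.

By (1) and the bounds of Ball and Vaaler, a rational flat $G$ of codimension $1\le j\le J$ in this hyperplane satisfies
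$$\frac{v(K\cap G)}{v(K)}\le2^{(j+1)/2}\,(2/U)^j\,2^j\le(8/U)^j.$$
So $K$ is $(U/8,U^2)$-spread, and Theorem 1 gives $\log\mathrm{BB}(K)=\Omega(U/\log^3U)$. ∎
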